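\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gs}{\mathscr{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Span}{\operatorname{Span}}

\title{On Rough Orbit Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
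\maketitle

\begin{abstract}
We prove the Stefan--Sussmann orbit theorem for Lipschitz vector fields, with no condition on Lie brackets. Every orbit of an arbitrary family of locally Lipschitz vector fields is a locally flat immersed topological submanifold. It is rectifiable and locally Ahlfors regular, and Sussmann's description of its tangent space holds almost everywhere. This answers a question of Montanari and Morbidelli.

The starting point is that the orbits of any family of continuous local isotopies are locally compact. For Osgood vector fields, in particular log-Lipschitz ones, we deduce that the orbits are the Carnot--Carath\'eodory leaves, and that they are manifolds when the ambient dimension is at most four. For isotopies that are $C^r$ in space and merely continuous in time, the orbits are $C^r$ submanifolds.

We also treat the H\"older subbundles of partially hyperbolic dynamics. Every accessibility class of a $C^2$ center bunched diffeomorphism is an injectively immersed $C^1$ submanifold. The center may have any dimension, and dynamical coherence is not assumed.
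\end{abstract}

\section{Introduction}

Let $\Mf$ be an $n$-dimensional manifold. Let $\Xc$ be a family of uniquely integrable continuous vector fields, each defined on an open subset of $\Mf$. The \textbf{orbit} $\Oh$ of a point $p$ is the set of all points
\[
e^{t_mX_m}\cdots e^{t_1X_1}(p),\qquad m\ge0,\quad X_j\in\Xc,\quad t_j\in\R.
\]
It carries the \textbf{orbit topology}, the finest topology for which all these expressions are continuous in $t$. For smooth vector fields there are three classical results.
\begin{itemize}[parsep=-0.3ex]
\item The Frobenius theorem and its singular version: under an involutivity condition, the orbits are integral manifolds of $\Xc$.
\item The Chow--Rashevskii theorem: under a bracket generating condition, the orbits are open.
\item The orbit theorem of Stefan \cite{Stefan} and Sussmann \cite{Sussmann}: under no condition at all, the orbits are immersed submanifolds.
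\end{itemize}

The first two have well developed nonsmooth versions. For example, Yao \cite[Theorem 2]{Yao} proves the singular Frobenius theorem for log-Lipschitz vector fields. The proof of the third pushes vector fields forward by flows and applies the constant rank theorem, and neither step is available below $C^1$. Montanari and Morbidelli \cite[Remark 1.2(c)]{MM} asked whether a version of the orbit theorem holds for Lipschitz vector fields. We show that it does.

\subsection{The Main Results}

For $X=(X_1,\dots,X_m)$ and $0<R\le\infty$, the Carnot--Carath\'eodory ball $B_X(p,R)$ is the set of endpoints of Lipschitz curves $c:[0,T]\to\Mf$ with $T<R$, $c(0)=p$, and $\dot c=\sum a_j(t)X_j(c)$, $\sum a_j^2\le1$, almost everywhere.

\begin{mainthm}[The orbit theorem for Lipschitz vector fields]\label{Main::Lip}
Let $\Mf$ be an $n$-dimensional $C^{1,1}$ manifold and let $\Xc$ be any family of locally Lipschitz vector fields. Let $\Oh$ be an orbit, of topological dimension $d$.
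\begin{enumerate}[parsep=-0.3ex,label=(\arabic*)]
\item\label{Lip::Flat} $\Oh$ is a connected, second countable topological $d$-manifold, and it is locally flat in $\Mf$. That is, for each $p\in\Oh$ there is a topological embedding $\Phi:\B^d\times\B^{n-d}\to\Mf$ with $\Phi(0,0)=p$, such that $\Phi(\cdot,0)$ is a homeomorphism onto an open subset of $\Oh$.
\item\label{Lip::Rect} Each $p\in\Oh$ has a $d$-rectifiable neighborhood $S$ in $\Oh$ such that $\Hc^d(S\cap B(x,r))\approx r^d$ for all $x\in S$ near $p$ and all small $r$.
\item\label{Lip::Tan} At $\Hc^d$-almost every $x\in\Oh$ the orbit has a $d$-dimensional tangent plane. It is spanned by those of the vectors
\[
\tfrac{d}{ds}\big|_{s=0}\ g\circ e^{sX}\circ g^{-1}(x),\qquad X\in\Xc,\quad g\text{ a finite composition of flow maps of }\Xc,
\]
that exist.
\item\label{Lip::Semi} The dimension of the orbit of $x$ is a lower semicontinuous function of $x\in\Mf$.
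\item\label{Lip::C1} Suppose that $\Xc=\{X_1,\dots,X_m\}$ is defined on all of $\Mf$, and that $B_X(p,R)$ is a neighborhood of $p$ in $\Oh$ for all $p\in\Oh$ and $R>0$. Then $\Oh$ is an immersed $C^1$ submanifold.
\end{enumerate}
\end{mainthm}

In general the orbits are not $C^1$, and \ref{Lip::Rect} is false for log-Lipschitz vector fields. See Example \ref{Exmp::Sharp}. We do not know whether $\Phi$ can always be chosen bi-Lipschitz.

Part of the picture survives below the Lipschitz class. We call $\Xc$ an \textbf{Osgood family} if there is one concave modulus of continuity $\omega$ with $\int_0^1dr/\omega(r)=\infty$ such that each $X\in\Xc$ locally has modulus $C\omega$. Every family of log-Lipschitz vector fields is Osgood.

\begin{mainthm}[Orbits of Osgood vector fields]\label{Main::Osg}
Let $\Xc$ be an Osgood family on an $n$-dimensional $C^{1,1}$ manifold $\Mf$. Let $\Oh$ be an orbit, of topological dimension $d$.
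\begin{enumerate}[parsep=-0.3ex,label=(\arabic*)]
\item\label{Osg::LC} $\Oh$ is locally compact and second countable, and $\Oh\to\Mf$ is locally an embedding.
\item\label{Osg::CC} If $\Xc=\{X_1,\dots,X_m\}$ is defined on all of $\Mf$, then $\Oh=B_X(p,\infty)$ for every $p\in\Oh$.
\item\label{Osg::Low} If $d\le3$ or $d=n$, then $\Oh$ is a topological manifold. In particular this is always so when $n\le4$.
\end{enumerate}
\end{mainthm}

For Lipschitz vector fields, \ref{Osg::CC} answers a second question in \cite[Remark 1.2(a)]{MM}.

If we ask for differentiability in space, then no differentiability in time is needed. Local isotopies and their orbits are defined in Section \ref{Sec::Iso}.

\begin{mainthm}[The orbit theorem with rough time dependence]\label{Main::Iso}
Let $r\ge1$ be an integer. Consider a family of continuous local isotopies $(h_t)$ of a $C^r$ manifold $\Mf$, such that each map $h_t$ is a $C^r$ diffeomorphism onto its image. Then every orbit is an injectively immersed $C^r$ submanifold.

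In particular this holds for the orbits of every subgroup of $\operatorname{Diff}^r(\Mf)$ that is path connected in the compact-open topology.
\end{mainthm}

Much of the interest in rough subbundles comes from dynamics. A diffeomorphism $f$ of a closed Riemannian manifold $\Mf$ is \textbf{partially hyperbolic} if it preserves a continuous splitting $T\Mf=E^s\oplus E^c\oplus E^u$ with the following property. There are continuous positive functions $\nu<\gamma<\hat\gamma^{-1}<\hat\nu^{-1}$, with $\nu,\hat\nu<1$, such that unit vectors $v^*\in E^*$ satisfy
\begin{equation}\label{Eqn::PH}
\|Df\,v^s\|<\nu,\qquad \gamma<\|Df\,v^c\|<\hat\gamma^{-1},\qquad \hat\nu^{-1}<\|Df\,v^u\|.
\end{equation}
It is \textbf{center bunched} if moreover $\max(\nu,\hat\nu)<\gamma\hat\gamma$. The subbundles $E^s$ and $E^u$ are in general only H\"older. They are tangent to continuous foliations $W^s$ and $W^u$ \cite{HPS}. The \textbf{accessibility class} of $p$ is the set of points that can be joined to $p$ by finitely many arcs, each lying in a leaf of $W^s$ or $W^u$.

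\begin{mainthm}[The orbit theorem for $E^s\oplus E^u$]\label{Main::Acc}
Let $f$ be a $C^2$, partially hyperbolic and center bunched diffeomorphism of a closed manifold. Then every accessibility class of $f$ is an injectively immersed $C^1$ submanifold.
\end{mainthm}

In particular each class is either open or has volume zero. Theorem \ref{Main::Acc} settles the bunched part of \cite[Problem 16]{HHU} in the $C^1$ category. Wilkinson \cite[Conjecture 1.3]{Wilkinson} conjectures that the classes are $C^r$ when $f$ is $C^r$ and $r$-bunched. We prove the $C^1$ conclusion for $C^2$ maps and do not address higher smoothness. The theorem was known for dynamically coherent $f$ with $\dim E^c=2$, by Rodriguez Hertz and V\'asquez \cite{RHV}, and for $\dim E^c=1$.

\subsection{Notations and Organization}

Manifolds are Hausdorff, second countable and without boundary. We write $\B^k$ for the open unit ball of $\R^k$, $\Hc^k$ for Hausdorff measure, and $\dim$ for covering dimension. The notation $a\approx b$ means $C^{-1}b\le a\le Cb$.

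Subsets of $\R^n$ converge in the sense of Kuratowski. Every sequence of sets has a convergent subsequence, and limits are closed. A plane $P$ is the \textbf{tangent plane} of $S$ at $x$ if $(S-x)/r\to P$ as $r\to0^+$. For an orbit we take $S$ to be a small neighborhood of $x$ in the orbit topology.

Section \ref{Sec::Tools} contains the tools. Section \ref{Sec::History} discusses earlier work and the origin of the ideas. We prove Theorems \ref{Main::Osg} and \ref{Main::Iso} in Section \ref{Sec::PfOsg}, Theorem \ref{Main::Lip} in Section \ref{Sec::PfLip}, and Theorem \ref{Main::Acc} in Section \ref{Sec::PfAcc}.

\section{The Tools}\label{Sec::Tools}

\subsection{Orbits of local isotopies are locally compact}\label{Sec::Iso}

Here $\Mf$ is a topological manifold. A \textbf{local isotopy} is a continuous map $(t,x)\mapsto h_t(x)\in\Mf$, defined on an open subset of $\R\times\Mf$, with two properties. Each $h_t$ is injective. For each $x$, the set of admissible $t$ is either empty or an interval containing $0$, and in the latter case $h_0(x)=x$. By invariance of domain, $(t,y)\mapsto h_t^{-1}(y)$ is also continuous on an open set. The flow of a uniquely integrable continuous vector field is a local isotopy.

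Fix a family of local isotopies. Let $\Gs$ be the set of finite compositions of the maps $h_t^{\pm1}$, on their natural domains, and let $\Oh$ be an orbit of $\Gs$.
\begin{itemize}[parsep=-0.3ex]
\item A \textbf{word} is a family
$w_t=g_m\circ(h^m_{t_m})^{\pm1}\circ g_{m-1}\circ\dots\circ(h^1_{t_1})^{\pm1}\circ g_0$, where $t\in\R^m$, the $h^j$ belong to our family, and the $g_j\in\Gs$ are fixed.
\item A \textbf{plot} is a map $F(t)=w_t(x)$ with $x\in\Oh$, possibly with a translated parameter. A \textbf{compact plot image} is a set $F(Q)$, where $Q$ is a compact subset of the domain of $F$.
\item A \textbf{motion at $x$} is a family $\phi_t=w_{t_0+t}\circ w_{t_0}^{-1}$, where $x$ is in the range of $w_{t_0}$. Thus $\phi_t(y)$ is defined for $(t,y)$ near $(0,x)$, and $\phi_0=\id$.
\end{itemize}
Freezing some parameters of a plot gives a plot. If $F$ is a plot and $w$ is a word, then $(t,u)\mapsto w_t(F(u))$ is a plot. The orbit topology is the finest topology that makes all plots continuous; for flows this is the topology of the introduction. It has the following properties.
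\begin{enumerate}[parsep=-0.3ex,label=(O\arabic*)]
\item\label{O1} $\Oh$ is path connected and locally path connected, and $\Oh\to\Mf$ is continuous. On a compact subset of $\Oh$, such as a compact plot image, the topologies of $\Oh$ and $\Mf$ agree.
\item\label{O2} For each word, $(t,x)\mapsto w_t(x)$ is continuous from its domain in $\R^m\times\Oh$ to $\Oh$. In particular $\Gs$ acts transitively on $\Oh$ by local homeomorphisms.
\end{enumerate}
Indeed $\Oh$ is a quotient of a disjoint union of open subsets of Euclidean spaces, which gives \ref{O1}. The product of a quotient map with $\id_{\R^m}$ is a quotient map, which gives \ref{O2}.

\begin{prop}\label{Prop::Open}
Let $d$ be the largest dimension of a compact plot image in $\Oh$. Then every compact plot image $K$ of dimension $d$ has nonempty interior in $\Oh$.
\end{prop}

\begin{proof}
We use \v Cech cohomology with compact supports and integer coefficients. On locally compact metric spaces of dimension at most $d$ we have $H_c^{d+1}=0$. By Alexandroff's characterization of dimension \cite[Chapter VIII]{HW}, there is an open $U\subseteq\Mf$ with $H^d_c(K\cap U)\neq0$. Choose a nonzero homomorphism $z:H^d_c(K\cap U)\to\R/\Z$.

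Call an open set $V\subseteq U$ \emph{null} if $z$ vanishes on the image of $H^d_c(K\cap V)\to H^d_c(K\cap U)$. By the Mayer--Vietoris sequence and $H^{d+1}_c=0$, a finite union of null sets is null. Since $H_c^d$ commutes with increasing unions, there is a largest null set. Its complement $S$ in $U$ is nonempty and contained in $K$.

We claim that if $x\in S$ and $\phi$ is a motion at $x$, then $\phi_t(x)\in S$ for all small $t$. The claim says that the preimage of $S$ under every plot is open. Hence $S$ is open in $\Oh$, which proves the proposition.

Choose open neighborhoods $B'\subset B\Subset U$ of $x$ such that, for all small $t$, the map $\phi_t$ is defined on $\overline B$, $\phi_t(x)\in B'$, and $\phi_t(\partial B)\cap B'=\varnothing$. Fix such a $t$ and put
\[
V=B'\setminus S,\qquad A=K\cap\overline B,\qquad K'=\bigcup_{0\le\lambda\le1}\phi_{\lambda t}(A).
\]
The set $V$ is null. The set $K'$ is a compact plot image, so $\dim K'\le d$. The maps of compact pairs $\phi_{\lambda t}:(A,K\cap\partial B)\to(K',K'\setminus V)$ are homotopic. They therefore induce the same homomorphism $H^d_c(K'\cap V)\to H^d_c(K\cap B)$. With $V_\lambda=B\cap\phi_{\lambda t}^{-1}(V)$, this homomorphism factors as
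\[
H^d_c(K'\cap V)\longrightarrow H^d_c\big(\phi_{\lambda t}(A)\cap V\big)\xrightarrow{\ \cong\ }H^d_c(K\cap V_\lambda)\longrightarrow H^d_c(K\cap B).
\]
The first arrow is restriction to a closed subset. It is surjective because $H^{d+1}_c$ of the complement vanishes. So the image of the last arrow does not depend on $\lambda$. Since $V_0=V$ is null, so is $V_1$. Hence $x\notin V_1$, that is, $\phi_t(x)\in S$.
\end{proof}

A \textbf{plaque} is an open subset $S$ of $\Oh$ with compact closure in $\Oh$. On a plaque the two topologies agree, so it is a locally closed subset of $\Mf$. If $\phi$ is a motion at $x\in S$, then \ref{O2}, applied to $\phi_t$ and $\phi_t^{-1}$, gives
\begin{equation}\label{Eqn::Plaque}
y\in S\iff\phi_t(y)\in S,\qquad\text{for all $(t,y)$ near $(0,x)$ in }\R^m\times\Mf.
\end{equation}
A motion at $p$ is \textbf{transitive} if $\{\phi_t(p):|t|<\eta\}$ is a neighborhood of $p$ in $\Oh$ for every small $\eta>0$.

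\begin{thm}\label{Thm::Plaque}
The orbit $\Oh$ is locally compact, second countable and of dimension $d$. At each point of $\Oh$ there is a transitive motion.
\end{thm}

\begin{proof}
By Proposition \ref{Prop::Open} and \ref{O2}, every point has a compact plot image as a neighborhood. So $\Oh$ is locally compact, and locally of dimension $d$.

Fix a metric on $\Mf$. Let $\varrho(x,y)$ be the infimum of the diameters of paths in $\Oh$ from $x$ to $y$. By local path connectedness, $\varrho$-balls are neighborhoods of their centers. Conversely the frontier in $\Oh$ of a plaque $S\ni x$ is compact, so it is at positive distance from $x$, and $S$ contains a $\varrho$-ball about $x$. Thus $\Oh$ is metrizable. Being connected and locally compact, it is second countable.

Let $F(t)=w_t(x_0)$ and $Q$ be such that $F(Q)$ has nonempty interior. Let $Q_1,Q_2,\dots$ be the intersections of $Q$ with closed rational balls. By Baire's theorem, some point $x=F(t_0)$ with $t_0\in Q$ lies on the frontier of none of the closed sets $F(Q_i)$. So $F(Q_i)$ is a neighborhood of $x$ whenever $t_0\in Q_i$. This means that $w_{t_0+t}\circ w_{t_0}^{-1}$ is transitive at $x$. Conjugation by $\Gs$ carries it to any other point.
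\end{proof}

\subsection{Plaques of Osgood vector fields}

In this subsection $\Xc$ is an Osgood family and $\Oh$ is an orbit of dimension $d$.

\begin{lem}\label{Lem::Bony}
Let $S$ be a plaque, and let $U\subseteq\Mf$ be an open set such that $S\cap U$ is closed in $U$. Let $X_1,\dots,X_m\in\Xc$ be defined on $U$. Let $c$ be a Lipschitz curve in $U$ with $\dot c=\sum a_j(t)X_j(c)$, where the $a_j$ are bounded. If $c$ meets $S$, then it lies in $S$.
\end{lem}

\begin{proof}
The set of $t$ with $c(t)\in S$ is closed. To see that it is open, work in a chart near such a time and let $u(t)=\dist(c(t),S)$. Suppose that $u$ and $c$ are differentiable at $t$ and $u(t)>0$. Let $q\in S$ be a nearest point to $c(t)$. Since $e^{sX_j}(q)\in S$ for small $s$, we have $X_j(q)\perp c(t)-q$. Therefore, almost everywhere,
\[
|u'(t)|=\frac{\big|\sum a_j(t)\langle X_j(c(t))-X_j(q),\,c(t)-q\rangle\big|}{u(t)}\le C\omega(u(t)).
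\]
The Osgood condition forces $u$ to vanish near any of its zeros.
\end{proof}

\begin{lem}\label{Lem::Product}
Suppose $d\ge1$ and let $j=\min(d,2)$. There are a plaque $S$ and a topological embedding $\Psi:\B^j\times\B^{n-j}\to\Mf$ such that $\Psi^{-1}(S)=\B^j\times\Sigma$ for a nonempty closed set $\Sigma\subseteq\B^{n-j}$.
\end{lem}

\begin{proof}
At every point of $\Oh$ some member of $\Xc$ is nonzero. Suppose that the members of $\Xc$ are collinear at every point of $\Oh$. Then each of them is tangent to every nonconstant integral arc in $\Oh$, and by uniqueness its flow moves points along that arc. By induction on the length of the word, every plot maps a neighborhood of each parameter into an integral arc. Hence $d=1$.

So there are $q\in\Oh$ and $X_1,\dots,X_j\in\Xc$ that are independent at $q$. In suitable coordinates centered at $q$ there are combinations $Y_i=\sum_l a_{il}X_l$ with $Y_ix^l=\delta_{il}$ for $1\le i,l\le j$. They have modulus $C\omega$, so they have flows. Put $\Psi(t,v)=e^{t_1Y_1}\cdots e^{t_jY_j}(0,v)$ for small $(t,v)$. The first $j$ coordinates of $\Psi(t,v)$ are $t$, so $\Psi$ is injective. If $S$ is a plaque through $q$, then Lemma \ref{Lem::Bony} shows that $\Psi(t,v)\in S$ if and only if $(0,v)\in S$. Now rescale $(t,v)$.
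\end{proof}

\subsection{Results from geometric topology}

A \textbf{generalized $k$-manifold} is a Euclidean neighborhood retract (ENR) $Z$ with $H_*(Z,Z\setminus\{z\};\Z)\cong H_*(\R^k,\R^k\setminus\{0\};\Z)$ for all $z\in Z$. It has dimension $k$. Recall that a locally closed, locally contractible subset of a Euclidean space is an ENR. We use the following known theorems.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} (Wilder; see \cite[Section V.16]{Bredon}.) A generalized manifold of dimension at most $2$ is a manifold.
\item\label{T2} (Quinn \cite{Quinn}.) A connected generalized manifold $Z$ has an index $i(Z)\in1+8\Z$. The index equals $1$ for manifolds, is multiplicative under products, and does not change on passing to a nonempty connected open subset. If $\dim Z\ge5$ and $i(Z)=1$, then $Z$ is resolvable, that is, it is the image of a manifold under a proper cell-like map.
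\item\label{T3} (Daverman \cite{Daverman}, Edwards \cite{Edwards}.) If $\Sigma$ is a generalized manifold of dimension at least $3$, then $\Sigma\times\R^2$ has the disjoint disks property. A resolvable generalized manifold of dimension at least $5$ with this property is a manifold.
\item\label{T4} (Bryant--Seebeck, \v Cernavski\u\i, Daverman, Chapman, Quinn; see \cite[Chapters 5--7]{DV} and \cite{Chapman}.) Let $n\ge5$ and $k<n$, and let $S$ be a topological $k$-manifold that is locally closed in $\R^n$. Suppose that every neighborhood $U$ in $\R^n$ of every point of $S$ contains a neighborhood $V$ of that point with the following property. If $n-k\ne2$, loops in $V\setminus S$ are contractible in $U\setminus S$. If $n-k=2$, the image of $\pi_j(V\setminus S)\to\pi_j(U\setminus S)$ is cyclic for $j=1$ and trivial for $j\ge2$. Then $S$ is locally flat.
\end{enumerate}
In the last case the cyclic image is automatically infinite for small $U$, by Alexander duality.

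\subsection{Bi-Lipschitz homogeneous sets with a tangent plane}\label{Sec::Homog}

In this subsection $S\subseteq\R^n$ is a locally closed set containing $0$ and satisfying two conditions.
\begin{enumerate}[parsep=-0.3ex,label=(H\arabic*)]
\item\label{H1} $S$ has a $k$-dimensional tangent plane $P$ at $0$.
\item\label{H2} There are $L\ge1$ and $r_0>0$ such that, for every $x\in S$ near $0$, there is an $L$-bi-Lipschitz embedding $g_x:B(0,r_0)\to\R^n$ with $g_x(0)=x$ and $g_x^{-1}(S)=S\cap B(0,r_0)$.
\end{enumerate}
The constant $L$ need not be close to $1$, so Reifenberg's theorem \cite{Reifenberg} does not apply. Write $\delta(y)=\dist(y,S)$, and $z=z'+z''$ with $z'\in P$ and $z''\perp P$. Condition \ref{H1} says that
\begin{equation}\label{Eqn::Tangent}
\delta(z)=|z''|+o(|z|)\qquad\text{as }z\to0.
\end{equation}

\begin{lem}[Normal dilations]\label{Lem::Dilation}
There is $M\ge1$ with the following property. For every $\Lambda>1$ there are a constant $C$, a neighborhood $U$ of $0$, and a continuous map $(\lambda,y)\mapsto\sigma_\lambda(y)\in\R^n$ on $[\Lambda^{-1},\Lambda]\times U$, such that
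\[
\sigma_1=\id,\qquad|\sigma_\lambda(y)-y|\le C\delta(y),\qquad M^{-1}\lambda\,\delta(y)\le\delta(\sigma_\lambda(y))\le M\lambda\,\delta(y).
\]
\end{lem}

\begin{proof}
The image of $g_x$ contains $B(x,r_0/L)$. Hence $L^{-1}\delta(z)\le\delta(g_x(z))\le L\delta(z)$ for small $z$, uniformly in $x$. For $a\in[\Lambda^{-1},\Lambda]$ define $\Theta^a_x$ near $x$ by
\[
\Theta_x^a\big(g_x(z)\big)=g_x(z'+az'').
\]
Then $|\Theta^a_x(y)-x|\le L^2\Lambda|y-x|$. Fix $\theta>0$. If $\delta(y)\ge\theta|y-x|$, and $|y-x|$ is small in terms of $\theta$ and $\Lambda$, then \eqref{Eqn::Tangent} gives
\begin{equation}\label{Eqn::OneStep}
(2L^2)^{-1}a\,\delta(y)\le\delta(\Theta^a_x(y))\le2L^2a\,\delta(y).
\end{equation}

Let $(\chi_i)_{i\ge1}$ be a Whitney partition of unity on $\R^n\setminus\overline S$. It is locally finite, and at most $N=N(n)$ of its members are nonzero at any point. There are points $x_i\in\overline S$ with $|y-x_i|\le C_n\delta(y)$ for $y\in\supp\chi_i$. When $y$ is near $0$, the relevant $x_i$ lie in $S$ and near $0$.

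For $y\in S$ put $\sigma_\lambda(y)=y$. For $y\notin S$ near $0$, define $\sigma_\lambda(y)$ by applying to $y$ the maps
\[
\Theta_{x_i}^{a_i},\qquad a_i=\lambda^{\chi_i(y)},\qquad\chi_i(y)\neq0,
\]
in increasing order of $i$. All the exponents are evaluated at the initial point $y$. Since $\Theta_x^1=\id$, the result is continuous off $S$.

By induction over the at most $N$ steps, each intermediate point $\tilde y$ satisfies $|\tilde y-x_i|\le C\delta(y)$ for all relevant $i$, and $\delta(\tilde y)\ge\delta(y)/C$, where $C=C(n,L,\Lambda)$. So \eqref{Eqn::OneStep} applies at every step once $U$ is small. As $\prod a_i=\lambda$, the estimates follow with $M=(2L^2)^N$. They also give continuity at the points of $S$.
\end{proof}

From now on we take $\Lambda=2M$. Then $\sigma_{1/\Lambda}$ at least halves $\delta$, and $\sigma_\Lambda$ at least doubles it.

\begin{prop}\label{Prop::Index}
Some connected open neighborhood $S_0$ of $0$ in $S$ is a generalized $k$-manifold. If $k\ge5$, then $i(S_0)=1$.
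\end{prop}

\begin{proof}
On a neighborhood of $0$, the iterates of $\sigma_{1/\Lambda}$ converge uniformly to a continuous map $\rho$ with values in $S$, and
\begin{equation}\label{Eqn::Retract}
|\rho(y)-y|\le C\delta(y).
\end{equation}
So $\rho$ is a retraction, and $S$ is an ENR near $0$.

Consider the germs at $0$ of $\pi:S\to P$, $\pi(y)=y'$, and of $\rho:P\to S$. The homotopy $\rho(y'+uy'')$, $0\le u\le1$, joins $\rho\pi$ to $\id_S$. The linear homotopy joins $\pi\rho$ to $\id_P$. By \eqref{Eqn::Tangent} and \eqref{Eqn::Retract}, all these maps move $y$ by $o(|y|)$, so they preserve the complement of $0$. Hence $S$ and $P$ have the same local homology at $0$. By \ref{H2}, $S$ has this local homology at all nearby points as well. This gives $S_0$.

To compute the index we deform $S_0$ to its tangent plane. Let
\[
Z=\{(y,s)\in\R^n\times(0,\infty):sy\in S_0\}\ \cup\ \big(P\times(-\infty,0]\big).
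\]
The set $Z$ is locally closed by \ref{H1}. It is connected, since both pieces are connected and $\{0\}\times\R\subseteq Z$. The part $\{s>0\}$ is homeomorphic to $S_0\times\R$, and the part $\{s<0\}$ is a manifold.

We check that $Z$ is a generalized $(k+1)$-manifold at each $z_0\in P\times\{0\}$. Put $\Pi(y,s)=(y',s)$. Put $R(y,s)=(\rho(sy)/s,\,s)$ for $s>0$, and $R(y,s)=(y,s)$ for $s\le0$. For bounded $y$ and $s\to0^+$ we have
\[
|\rho(sy)/s-y|\le C\delta(sy)/s\le C|y''|+o(1).
\]
So $R$ is continuous at the points of $P\times\{0\}$. Near $z_0$ we therefore have continuous maps $\Pi:Z\to P\times\R$ and $R:P\times\R\to Z$. The homotopy $R(y'+uy'',s)$ joins $R\Pi$ to $\id_Z$, and the linear homotopy joins $\Pi R$ to the identity.

All these maps preserve $s$ and fix $P\times\{0\}$ pointwise. Hence they preserve the complement of $z_0$, and $Z$ has the local homology of $P\times\R$ at $z_0$. The first homotopy also deforms a small neighborhood of $z_0$, inside a slightly larger one, to a map that factors through a ball of $P\times\R$. So $Z$ is locally contractible at $z_0$.

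Thus $Z$ is a connected generalized manifold that contains a manifold as an open subset. By \ref{T2}, $i(S_0)=i(S_0\times\R)=i(Z)=1$.
\end{proof}

\begin{prop}\label{Prop::Complement}
Suppose $k<n$. There is $C$ such that, for all small $r$, the inclusion $B(0,r)\setminus S\to B(0,Cr)\setminus S$ factors up to homotopy through the sphere $\mathbb S^{n-k-1}$.
\end{prop}

\begin{proof}
For $y\in B(0,r)\setminus S$ define a path by $y_0=y$ and
\[
y_{j+u}=\sigma_{\Lambda^u}(y_j),\qquad j=0,1,2,\dots,\quad0\le u\le1.
\]
As long as it is defined, $\delta(y_{j+1})\ge2\delta(y_j)$ and $\delta(y_{j+u})\approx\delta(y_j)$. Summing geometric series, we get
\[
|y_\tau-y|\le C\delta(y_\tau),\qquad\int_0^\tau\delta(y_u)\,du\le C\delta(y_\tau),\qquad\delta(y_\tau)\le C\Big(\delta(y)+\int_0^\tau\delta(y_u)\,du\Big).
\]
So, for small $r$, the integral reaches the value $r$ before the path leaves the domain of $\sigma$. Let $\tau(y)$ be the time at which this happens. It is continuous in $y$, because the integral is continuous in $(\tau,y)$ and strictly increasing in $\tau$. We have $\delta(y_{\tau(y)})\approx r$, and $|y_\tau|\le Cr$ for $\tau\le\tau(y)$.

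By \eqref{Eqn::Tangent}, the homotopy $y\mapsto y_{u\tau(y)}$, $0\le u\le1$, ends in the set $\{|z'|\le Cr,\ r/C\le|z''|\le Cr\}$. This set has the homotopy type of $\mathbb S^{n-k-1}$, and by \eqref{Eqn::Tangent} again it misses $S$ when $r$ is small.
\end{proof}

\subsection{A criterion for $C^1$ submanifolds}

\begin{lem}\label{Lem::C1}
Let $S\subseteq\R^n$ be locally closed. Suppose that for each $x\in S$ there is an invertible linear map $A$ with the following property: whenever $x_k\to x$ and $x_k'\to x$ in $S$, $r_k\to0^+$, and
\[
(S-x_k)/r_k\to D,\qquad(S-x'_k)/r_k\to D',
\]
we have $AD\subseteq D'$. Then $S$ is a $C^1$ submanifold near each of its points.
\end{lem}

\begin{proof}
Fix $x$. Let $\mathcal P$ be the set of limits $v=\lim(y_k-x_k)/r_k$ with $x_k,y_k\to x$ in $S$ and $r_k\to0^+$. Let $\mathcal C$ be the set of $v$ such that $\dist(y+sv,S)/s\to0$ as $y\to x$ in $S$ and $s\to0^+$. Then $\mathcal P$ is a symmetric cone, $\mathcal C$ is a convex cone, and $\mathcal C\subseteq\mathcal P$.

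Let $v\in\mathcal P$ be given by sequences as above, and let $\eps>0$. There is a neighborhood $U$ of $x$ such that
\[
\dist(y+r_kAv,S)\le\eps r_k\qquad\text{for all $y\in S\cap U$ and all large $k$}.
\]
Otherwise a subsequence would contradict the hypothesis. Iterate this inequality $\lfloor s/r_k\rfloor$ times and let $k\to\infty$. We get $\dist(y+sAv,S)\le\eps s$ for $y\in S$ near $x$ and small $s$. So $A\mathcal P\subseteq\mathcal C$, and therefore $A(\Span\mathcal P)\subseteq\mathcal C\subseteq\mathcal P$. Comparing dimensions, $\mathcal P=\mathcal C=:E_x$ is a linear subspace.

Let $\pi$ be the orthogonal projection onto $E_x$. Since $\mathcal P=E_x$, chords of $S$ near $x$ make a small angle with $E_x$. So near $x$ the set $S$ is a Lipschitz graph over a subset of $E_x$.

This subset is a neighborhood of $\pi x$. Indeed, for $a\in E_x$ near $\pi x$, minimize $|\pi y-a|$ over a small compact neighborhood of $x$ in $S$. The minimizer $y$ is close to $x$. If $\pi y\ne a$, we could lower the value by moving in $S$ approximately in the direction of $a-\pi y$. This uses $\mathcal C=E_x$, and the fact that the limit defining $\mathcal C$ is uniform on the unit sphere of $E_x$.

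At each nearby $y\in S$, the subspace $E_y$ is the set of all limits of rescaled chords of this Lipschitz graph. It is therefore the graph of a linear map on $E_x$. So the graphing function is strictly differentiable at every point, and hence it is $C^1$.
\end{proof}

\section{The Theorems and Their Proofs}

\subsection{History remarks and origin of the ideas}\label{Sec::History}

The Lipschitz Frobenius theorem is due to Simi\'c \cite{Simic} and Rampazzo \cite{Rampazzo}. Montanari and Morbidelli \cite{MM} proved the singular version for Lipschitz fields with bounded structure coefficients. Yao \cite{Yao} extended both to log-Lipschitz fields, with brackets taken in the sense of distributions. Bianchini and Talamini \cite{BT} treat commuting flows of Sobolev fields, and Rampazzo and Sussmann \cite{RS} give a nonsmooth Chow theorem. All these results assume a bracket condition, and the condition determines the dimension of the orbit in advance.

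Without such a condition the dimension has to come from the orbit itself. Proposition \ref{Prop::Open} rests on the fact that a cycle of top dimension cannot be moved off its support. Arguments of this kind were used by Montgomery \cite{Montgomery} for locally homogeneous spaces, and by Gleason and Palais \cite{GP} to prove that certain arcwise connected groups are locally compact. We apply the idea to an orbit, with no restriction on the dimension of the group. The Baire argument in Theorem \ref{Thm::Plaque} is of the type introduced by Effros \cite{Effros}. The computation in Lemma \ref{Lem::Bony} is Bony's \cite{Bony}.

Repov\v s, Skopenkov and \v S\v cepin \cite{RSS} proved that locally compact $C^1$-homogeneous sets are submanifolds, and Lemma \ref{Lem::C1} is a variant of their theorem. Wilkinson \cite{Wilkinson} brought that theorem into the study of accessibility. In \cite{RHV} the local structure needed to apply it comes from the topology of the plane, which is the reason for the restriction $\dim E^c=2$. For left translations on a Lie group, Theorem \ref{Main::Iso} is Yamabe's theorem on arcwise connected subgroups \cite{Yamabe}.

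For Lipschitz homogeneity the theorem of \cite{RSS} is false, as the Cantor set shows. Section \ref{Sec::Homog} takes its place. The use of \ref{T2} and \ref{T3} for limits of uniformly locally contractible spaces goes back to Grove, Petersen and Wu \cite{GPW}. The estimate in Section \ref{Sec::PfAcc} is close in spirit to the holonomy estimates of \cite{PSW} and \cite{BW}.

\subsection{Proof of Theorems \ref{Main::Osg} and \ref{Main::Iso}}\label{Sec::PfOsg}

\begin{proof}[Proof of Theorem \ref{Main::Osg}]
\ref{Osg::LC} follows from Theorem \ref{Thm::Plaque} and \ref{O1}.

\ref{Osg::CC}: Clearly $\Oh\subseteq B_X(p,\infty)$. Let $c$ be a curve as in the definition of $B_X(p,\infty)$. Apply Lemma \ref{Lem::Bony} to a plaque of the orbit of $c(t)$, for each $t$. We see that the orbit of $c(t)$ is locally constant in $t$, so $c$ stays in $\Oh$.

\ref{Osg::Low}: By \ref{O2} it is enough to find one point with a Euclidean neighborhood. If $d=0$, the orbit is a point. If $d=n$, a plaque has interior points in $\Mf$ \cite[Chapter IV]{HW}.

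Let $1\le d\le3$ and apply Lemma \ref{Lem::Product}. When $d=3$, the set $\Sigma$ is locally path connected and not discrete, so it contains an arc. In every case $\Oh$ contains a closed $d$-cell. A small such cell is a closed subset of a compact plot image, so it is itself a compact plot image. By Proposition \ref{Prop::Open} it has nonempty interior in $\Oh$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main::Iso}]
A set $S$ is \emph{$C^r$-homogeneous} if for all $x,y\in S$ some germ of ambient $C^r$ diffeomorphism takes the germ $(S,x)$ onto the germ $(S,y)$. A locally compact $C^r$-homogeneous set is a $C^r$ submanifold. This is \cite{RSS} for $r=1$, together with \cite[Theorem B]{Wilkinson} for $r\ge2$.

By Theorem \ref{Thm::Plaque} the orbit is covered by plaques, and they are locally compact. By \ref{O2}, the maps in $\Gs$ make each plaque $C^r$-homogeneous. For the last assertion, take the family of all paths in the subgroup that start at the identity, extended to be constant outside $[0,1]$.
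\end{proof}

\subsection{The Lipschitz orbit theorem: proof of Theorem \ref{Main::Lip}}\label{Sec::PfLip}

Now every word is locally Lipschitz in $(t,x)$, and locally bi-Lipschitz in $x$, locally uniformly in $t$. We work in charts and use the basic theory of integral currents \cite[Sections 3.2 and 4.1]{Federer}.

Let $k$ be the largest rank of $dF(t)$, where $F$ runs over the plots of $\Oh$ and $t$ over the points at which $F$ is differentiable. If $k=0$ then $\Oh$ is a point and there is nothing to prove, so assume $k\ge1$.

\medskip\noindent\emph{Step 1: an invariant current.}
By freezing parameters we obtain a plot $F(t)=w_t(x_0)$, $t\in\R^k$, such that $dF(0)$ exists and is injective. Let $\pi$ be the orthogonal projection onto its range. On a small closed ball $Q$ about $0$, the map $\pi F$ has degree $\pm1$ at $\pi F(0)$. Hence the integral current
\[
T=F_\#[Q]
\]
is nonzero. Its mass measure $\mu$ is $k$-rectifiable, and $\mu(F(\partial Q))=0$. So $S=\supp T\setminus F(\partial Q)$ is a nonempty subset of $F(Q)$.

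Let $x\in S$ and let $\phi$ be a motion at $x$. We claim that
\begin{equation}\label{Eqn::Invariant}
(\phi_t)_\#T=T\quad\text{in a fixed neighborhood of $x$, for all small }t.
\end{equation}
Choose $r$ so small that $\overline B(x,3r)$ misses $F(\partial Q)$ and lies in the domain of $\phi_t$ for small $t$. Choose a finite union of cubes $Q'\subseteq Q$ that contains $Q\cap F^{-1}(\overline B(x,2r))$ in its interior and satisfies $F(Q')\subset B(x,3r)$. Then $T'=F_\#[Q']$ equals $T$ in $B(x,2r)$.

Let $t,t'$ be small and differ in one coordinate. Put $G(\tau,u)=\phi_\tau(F(u))$ for $\tau$ in the segment $[t,t']$. This is a plot with $k+1$ parameters. By the choice of $k$ its $(k+1)$-dimensional Jacobian vanishes almost everywhere, so $G_\#([t,t']\times Q')=0$. Taking the boundary gives
\[
(\phi_{t'})_\#T'-(\phi_t)_\#T'=G_\#([t,t']\times\partial Q').
\]
The right side is supported outside $B(x,r)$. Changing one coordinate at a time, we obtain \eqref{Eqn::Invariant}.

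In particular $\phi_t(x)\in S$ for small $t$. So $S$ is open in $\Oh$, and it is a plaque.

\medskip\noindent\emph{Step 2: Ahlfors regularity and a tangent plane.}
At $\mu$-almost every point, the rescalings of $\mu$ converge weakly to a positive multiple of $\Hc^k$ on a $k$-plane. Take such a point of $S$ as the origin, and call the plane $P$. Then $\mu(B(0,r))\approx r^k$ for small $r$.

Let $\phi$ be a transitive motion at $0$, given by Theorem \ref{Thm::Plaque}. For small $t$ the maps $\phi_t$ are $L$-bi-Lipschitz on a fixed ball. Every $x\in S$ near $0$ equals $\phi_t(0)$ for such a $t$. By \eqref{Eqn::Plaque}, condition \ref{H2} holds with $g_x=\phi_t$. By \eqref{Eqn::Invariant},
\[
L^{-k}\mu(B(0,r/L))\le\mu(B(x,r))\le L^k\mu(B(0,Lr)).
\]
So $\mu(B(x,r))\approx r^k$ for all $x\in S$ near $0$ and all small $r$. It follows that $\mu$ is comparable to $\Hc^k$ on $S$ near $0$. The lower bound also turns the weak convergence of the rescaled measures into convergence of their supports. Thus \ref{H1} holds.

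\medskip\noindent\emph{Step 3: $\Oh$ is a manifold.}
By Proposition \ref{Prop::Index}, Theorem \ref{Thm::Plaque} and \ref{O2}, the orbit is a connected generalized $k$-manifold. In particular $k=d$. If $d\ge5$, then $i(\Oh)=1$ by \ref{T2}.

By Lemma \ref{Lem::Product}, an open subset of $\Oh$ is homeomorphic to $\R^j\times\Sigma$, where $j=\min(d,2)$. The set $\Sigma$ is a retract of an ENR, so it is an ENR. By the K\"unneth formula it is a generalized $(d-j)$-manifold. If $d\le4$, then $\Sigma$ is a manifold by \ref{T1}. If $d\ge5$, then each component of $\R^2\times\Sigma$ has index $1$, so it is resolvable by \ref{T2} and is a manifold by \ref{T3}. In both cases \ref{O2} shows that $\Oh$ is a manifold.

\medskip\noindent\emph{Step 4: local flatness.}
If $d=n$, this is invariance of domain. If $d\le2$, then $\Sigma$ is discrete and $\Psi$ gives a flattening. If $d=3$ and $n=4$, then $\Sigma$ is a $1$-manifold in the plane, and we apply the Schoenflies theorem. The maps in $\Gs$ carry these flattenings to all points of $\Oh$.

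In the remaining cases $n\ge5$. By Proposition \ref{Prop::Complement}, the hypothesis of \ref{T4} holds at $0$. It is invariant under ambient homeomorphisms, so it holds at every point of every plaque. This proves \ref{Lip::Flat}.

\medskip\noindent\emph{Step 5: the remaining assertions.}
Step 2 gives \ref{Lip::Rect} at one point, and the locally bi-Lipschitz maps in $\Gs$ give it at every point.

As in Step 2, \ref{Lip::Rect} implies that there is a $d$-dimensional tangent plane at almost every $x\in\Oh$. The vectors in \ref{Lip::Tan} are velocities of curves in a plaque, so they lie in this plane. Conversely, countably many plots $g\circ F$ with $g\in\Gs$ cover $\Oh$. By Rademacher's theorem and the area formula, almost every $x\in\Oh$ is the image of a parameter at which one of them is differentiable and has rank $d$. Up to sign, the $d$ partial derivatives there are vectors of the form in \ref{Lip::Tan}. This proves \ref{Lip::Tan}.

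In Step 1 the point $x_0$ can be any point of $\Oh$, since we may change the map $g_0$ in the word. For $x\in\Mf$ near $x_0$, the Lipschitz map $t\mapsto\pi w_t(x)$ still has nonzero degree on $Q$. So its image has interior points, and it has rank $d$ somewhere. By Step 3 the orbit of $x$ has dimension at least $d$. This proves \ref{Lip::Semi}.

Under the assumption of \ref{Lip::C1}, let $x_k,x'_k\to x$ in a plaque $S$. There are controls with $\sum a_j^2\le1$ that steer $x_k$ to $x_k'$, through $x$, in times tending to $0$. The same controls define maps $g_k$ on a fixed neighborhood of $x$. By Gronwall's inequality the Lipschitz constant of $g_k-\id$ tends to $0$. By Lemma \ref{Lem::Bony}, $g_k$ maps the points of $S$ near $x$ into $S$. So Lemma \ref{Lem::C1} applies with $A=\id$. \qed

\subsection{Accessibility classes: proof of Theorem \ref{Main::Acc}}\label{Sec::PfAcc}

In every foliation chart $\R^l\times\R^{n-l}\to\Mf$ of $W^s$ or $W^u$, consider the coordinate translations along the leaves. These flows form an $f$-invariant family of local isotopies, and its orbits are the accessibility classes. Let $\Oh$ be one of them. By \ref{O2}, applied in a foliation chart, there is $\eps_0>0$ with the following property, for $*=s$ and for $*=u$.
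\begin{enumerate}[label=(O3)]
\item\label{O3} If $x_k\to x$ in $\Oh$, if $y_k\in W^*(x_k)$ is at leaf distance at most $\eps_0$ from $x_k$, and if $y_k\to y$ in $\Mf$, then $y_k\to y$ in $\Oh$.
\end{enumerate}
The holonomies of $W^s$ and $W^u$ need not be Lipschitz, so Theorem \ref{Main::Iso} does not apply. We verify the hypothesis of Lemma \ref{Lem::C1} directly.

On tangent spaces we use the norm $|v|=\|v^s\|+\|v^c\|+\|v^u\|$, and we write $E^{cs}=E^s\oplus E^c$. Put
\[
\lambda=\hat\gamma^{-1},\qquad\theta=\max(\nu\lambda/\gamma)<1,\qquad\kappa=\max(\hat\nu\lambda)<1.
\]
Given $x$, let $\nu_j=\prod_{i<j}\nu(f^ix)$, and define $\gamma_j$ and $\lambda_j$ in the same way. The inequalities in \eqref{Eqn::PH} are strict. So at all points of a ball of uniform radius they hold with the functions evaluated at the center of the ball.

\begin{lem}[An almost parallelogram]\label{Lem::Quad}
There are $s_0,C>0$ with the following property. Let $x'\in W^s(x)$ be at leaf distance at most $s\le s_0$ from $x$, and identify points near $x$ with vectors by $\exp_x$. For every small $z\in E^{cs}_x$ there are $a\in W^u(z)$ and $c\in W^s(a)$ such that
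\[
|c-x'-a|\le Cs|z|.
\]
The leaf distance from $z$ to $a$ is $o(|z|)$ as $z\to0$, uniformly in $x$. The leaf distance from $a$ to $c$ is at most $Cs$.
\end{lem}

\begin{proof}
Let $f_j$ be the expression of $f$ in the exponential charts at $f^jx$ and $f^{j+1}x$. These maps fix $0$ and are uniformly $C^2$. Near $0$, local stable and unstable leaves are graphs of small slope over $E^s$ and $E^u$.

Fix a small $\eps>0$, and let $s_0\le\eps$. Let $0<\rho=|z|<\eps$, and let $N$ be the first index with $\nu_N/\gamma_N\le\rho/\eps$. By center bunching,
\begin{equation}\label{Eqn::Small}
\lambda_j\rho\le\eps\theta^j\le\eps\qquad\text{for }j<N.
\end{equation}
The bounds below show inductively that all points we consider stay within $O(\eps)$ of the origin.

\emph{Choice of $a$.} Put $z_0=z$. Let $z_{j+1}$ be the point where the local unstable leaf of $f_j(z_j)$ meets $E^{cs}$. The $E^u$-component of $f_j(z_j)$ is $O(|z_j|^2)$, and so is the leaf distance from $f_j(z_j)$ to $z_{j+1}$. Hence $|z_j|\le\lambda_j\rho$ for $j\le N$, if $\eps$ is small.

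Let $a_j=f^{j-N}(z_N)$ and $a=a_0$. The unstable leaf distance $u_j$ between $a_j$ and $z_j$ satisfies $u_N=0$ and $u_j\le\hat\nu(f^jx)\big(u_{j+1}+C(\lambda_j\rho)^2\big)$. Therefore
\[
u_j\le C\lambda_j\rho\sum_{i=j}^{N-1}\kappa^{i-j}\lambda_i\rho.
\]
By \eqref{Eqn::Small} we get $|a_j|\le2\lambda_j\rho$, and $u_0\le C\rho\sum_{i\ge0}\kappa^i\min(\eps,\lambda_i\rho)=o(\rho)$.

\emph{Choice of $c$.} Let $c$ be the point of the local stable leaf of $a$ that has the same $E^s$-component as $x'+a$. Its leaf distance from $a$ is at most $Cs$. In the chart at $f^jx$ put
\[
e_j=f^j(x'),\qquad c_j=f^j(c),\qquad b_j=c_j-e_j-a_j.
\]
Then $b_0^s=0$, and $|e_j|+|c_j-a_j|\le Cs\nu_j$ for $j\le N$. Since $f_j$ is $C^2$, we have $f_j(e_j+a_j)-f_j(e_j)-f_j(a_j)=O(|e_j||a_j|)$. Thus
\[
b_{j+1}=Df_j(0)\,b_j+O(\eps|b_j|)+O(s\rho\,\nu_j\lambda_j).
\]
Let $\Delta_j=|b_j^c|+|b_j^u|-|b^s_j|$. For small $\eps$, the strict inequalities in \eqref{Eqn::PH} absorb the term $O(\eps|b_j|)$, and we get
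\[
\Delta_{j+1}\ge\gamma(f^jx)\,\Delta_j-Cs\rho\,\nu_j\lambda_j.
\]
Now $\eps$ is fixed. Divide by $\gamma_{j+1}$ and sum over $j<N$. By the choice of $N$,
\[
|b_0|=\Delta_0\le\frac{|b_N|}{\gamma_N}+Cs\rho\sum_{j\ge0}\theta^j\le Cs\,\frac{\nu_N}{\gamma_N}+Cs\rho\le Cs\rho.\qedhere
\]
\end{proof}

We decrease $s_0$ so that $Cs_0\le\eps_0$. Fix $r_k\to0^+$. For $x_k\to x$ in $\Oh$, the \emph{blow-up along $(x_k)$} is the limit $D\subseteq T_x\Mf$ of $(S-x_k)/r_k$, when it exists. Here $S$ is a plaque through $x$, and the result depends neither on the plaque nor on the chart.

If $y_k\to x$ in $S$ and $u\in E^s_x$, the local stable leaf of $y_k$ contains a point $y_k+r_ku+o(r_k)$. By \ref{O3} this point lies in $S$ for large $k$. The same holds for $E^u_x$. Therefore
\begin{equation}\label{Eqn::Saturated}
D=E^s_x\oplus(D\cap E^c_x)\oplus E^u_x.
\end{equation}

\begin{lem}\label{Lem::Holonomy}
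Suppose $s_0$ is small, and let $x'\in W^s(x)$ be at leaf distance at most $s_0$ from $x\in\Oh$. There is a linear isomorphism $H:E^c_x\to E^c_{x'}$, depending only on $x$ and $x'$, with the following property. Let $x_k\to x$ and $x'_k\to x'$ in $\Oh$, where $x_k'\in W^s(x_k)$ is at leaf distance at most $s_0$ from $x_k$. If the blow-ups $D$ and $D'$ along these sequences exist, then $H(D\cap E^c_x)\subseteq D'$.
\end{lem}

\begin{proof}
Let $J_m:T_{f^mx}\Mf\to T_{f^mx'}\Mf$ be the differential of $\exp_{f^mx}$ at the small vector that represents $f^mx'$. Let $B_m$ be the restriction of $J_m$ to $E^c$, followed by the projection onto $E^c$ along $E^s\oplus E^u$. For small $s_0$ the maps $B_m^{\pm1}$ are uniformly bounded. Since $f$ is $C^2$ and preserves the splitting, $B_{m+1}Df-Df\,B_m=O(\nu_m)$ on $E^c$. Put
\[
H_m=Df^{-m}\circ B_m\circ Df^m:E^c_x\to E^c_{x'}.
\]
Both $H_{m+1}-H_m$ and $H_{m+1}^{-1}-H_m^{-1}$ are $O(\nu_m\lambda_m/\gamma_m)=O(\theta^m)$. So $H_m$ converges to an isomorphism $H$.

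Let $v\in D\cap E_x^c$, and choose $y_k\to x$ in $\Oh$ with $\exp_{x_k}^{-1}(y_k)/r_k\to v$. Move $y_k$ along its unstable leaf to a point $z_k$ of $E^{cs}_{x_k}$, in the chart $\exp_{x_k}$. We still have $z_k/r_k\to v$. Apply Lemma \ref{Lem::Quad} to $x_k$, $x'_k$ and $z_k$. By \ref{O3}, the resulting points $c_k$ converge to $x'$ in $\Oh$. Passing to a subsequence along which $(c_k-x'_k)/r_k$ converges, we get
\[
\dist(J_0v,D')\le Cs|v|,
\]
where $s$ is the upper limit of the leaf distances between $x_k$ and $x'_k$.

Apply the same argument to the sequences $f^mx_k$ and $f^mx'_k$ and the vector $Df^mv$. The blow-ups are now $Df^mD$ and $Df^mD'$, and $s\le s_0\nu_m$. Project to $E^c$, using \eqref{Eqn::Saturated}, and pull back by $Df^{-m}$. This gives $\dist(H_mv,D')\le C\theta^m|v|$. Since $D'$ is closed, $Hv\in D'$.
\end{proof}

Replacing $f$ by $f^{-1}$ gives the same lemma for $W^u$.

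\begin{proof}[Proof of Theorem \ref{Main::Acc}]
Let $S$ be a plaque and $x\in S$. Take a transitive motion $w_{t_0+t}\circ w_{t_0}^{-1}$ at $x$, and let $q=w_{t_0}^{-1}(x)$. Write $w$ as a composition of flow maps, and subdivide their times. For small $t$ we obtain a chain
\[
q=x^0(t),\ x^1(t),\ \dots,\ x^l(t)=w_{t_0+t}(q).
\]
Each $x^i(t)$ is continuous in $t$ for the orbit topology. Consecutive points lie on one stable or unstable leaf, at leaf distance at most $s_0$.

Let $x_k,x_k'\to x$ in $S$ have blow-ups $D$ and $D'$. By transitivity, $x_k=x^l(t_k)$ and $x'_k=x^l(t'_k)$ with $t_k,t_k'\to0$. Pass to a subsequence so that the blow-ups along all the sequences $x^i(t_k)$ and $x^i(t_k')$ exist. Apply Lemma \ref{Lem::Holonomy} to each link, going from $x_k$ back to $q$ and then forward to $x'_k$. We get an automorphism of $E^c_x$ that maps $D\cap E^c_x$ into $D'$. It depends only on the chain $x^0(0),\dots,x^l(0)$, and not on the sequences.

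Extend this automorphism by the identity on $E^s_x\oplus E^u_x$, and call the result $A$. By \eqref{Eqn::Saturated}, $AD\subseteq D'$. So Lemma \ref{Lem::C1} shows that every plaque is a $C^1$ submanifold. By Theorem \ref{Thm::Plaque}, $\Oh$ is a connected, second countable, injectively immersed $C^1$ submanifold.
\end{proof}

\subsection{An example for sharpness, and two problems}

\begin{example}\label{Exmp::Sharp}
Let $\beta\in C^\infty(\R)$ vanish for $x\le0$ and be positive for $x>0$. For a continuous function $u$, consider the vector fields on $\R^3$
\[
X=\partial_x+\beta'(x)u(y)\,\partial_z,\qquad Y=\beta(-x)\,\partial_y.
\]
The orbit of the origin is the surface $\{z=\beta(x)u(y)\}$.

For $u(y)=|y|$ the fields are Lipschitz and the orbit is not $C^1$. For $u(y)=\sum_{j\ge1}2^{-j}\cos(2^jy)$ the fields belong to the Zygmund class, so they are log-Lipschitz. This $u$ is nowhere differentiable, and so it has infinite variation on every interval. The orbit then has infinite area near each point with $x>0$. Thus Theorem \ref{Main::Lip} \ref{Lip::Rect} fails for log-Lipschitz vector fields.
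\end{example}

Our methods leave the following questions open.

\begin{prob}
Can the map $\Phi$ in Theorem \ref{Main::Lip} \ref{Lip::Flat} always be chosen bi-Lipschitz?
\end{prob}

\begin{prob}
Is every orbit of a family of log-Lipschitz vector fields a topological manifold when $n\ge5$?
\end{prob}

\end{document}
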